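\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{para}[equation]{}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fX}{\mathfrak X}
\newcommand{\hW}{\widehat W}
\newcommand{\tW}{\widetilde W}
\newcommand{\tO}{\widetilde{\mathcal O}}
\newcommand{\tF}{\widetilde F}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\dR}{\mathrm{dR}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
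\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\dlog}{dlog}

\begin{document}

\title{Congruences between Hodge degrees of $p$-adic local systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The degree of the Griffiths line bundle of a de Rham $\Z_p$-local system on a curve is determined modulo $p^m$ by the geometric monodromy modulo $p^k$, where $k$ depends only on $p$, $m$ and the rank. This gives congruences between Faltings heights, and between degrees of curves on any Shimura variety.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Statement of the main result}

Let $(\mathbf G,\mathbf X)$ be a Shimura datum and $p$ a prime. A curve mapping to the Shimura variety $\Sh_{\mathrm K}(\mathbf G,\mathbf X)$ has two basic invariants. One is its degree, an integer computed by integrating a curvature form. The other is its monodromy in the tower of covers obtained by shrinking the level at $p$. The integral models of Kisin--Pappas--Zhou \cite{KPZ} describe the bottom of this tower, where the level is parahoric. This paper concerns the higher layers. We show that a finite layer determines the degree to any prescribed $p$-adic precision, and that the layer required does not depend on the curve. The result holds for general de Rham local systems, and we state it in that form.

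\begin{para}\label{setup}
Let $K/\Q_p$ be a finite extension, $X$ a smooth projective geometrically connected curve over $K$, and $U=X\smallsetminus D$ a dense open subset. Call a $\Z_p$-local system $L$ on $U$ \emph{admissible} if it is de Rham and its geometric monodromy around $D$ is unipotent. By \cite{LZ}, \cite{DLLZ}, it then determines a vector bundle $H$ on $X$ with a logarithmic connection $\nabla$ having nilpotent residues, and a filtration $\Fil^\bullet H$ by subbundles satisfying Griffiths transversality. Set
\[
\cG(L)=\bigotimes_i(\det\gr^iH)^{\otimes i},\qquad h(L)=\deg\cG(L).
\]
For the cohomology of a smooth projective family, $\cG(L)$ is the Griffiths line bundle of the variation of Hodge structure.
\end{para}

\begin{thm}\label{main}
Given a prime $p$ and integers $r,m\geq1$, there is an integer $k=k(p,r,m)$ with the following property. Let $K$ and $U$ be arbitrary, and let $L_1,L_2$ be admissible local systems of rank $r$ on $U$. If $L_1/p^k\simeq L_2/p^k$ on $U_{\bar K}$, then
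\[
h(L_1)\equiv h(L_2)\pmod{p^m}.
\]
If both filtrations have $\gr^i=0$ for $i\neq0,1$, one can take $k=m+2r^2+7$.
\end{thm}

The integer $k$ is independent of $K$, of the genus, of the number of punctures and of the Hodge--Tate weights. The theorem has the following consequences over the complex numbers.

\begin{cor}\label{ab}
Let $A_1,A_2$ be semistable abelian varieties of dimension $g$ over the function field of a complex curve. If $k\geq8g^2+7$ and $A_1[p^k]\simeq A_2[p^k]$, then their Faltings heights satisfy
\[
\deg\omega_{A_1}\equiv\deg\omega_{A_2}\pmod{p^{\,k-8g^2-7}}.
\]
\end{cor}

The isomorphism need not respect any Weil pairing. Linear growth in $k$ is the correct order: for $p\geq5$, the universal elliptic curve over $X(p^k)$ has constant $p^k$-torsion and height of valuation $3k-2$. In characteristic $\ell\neq p$ the statement is false, as one sees by comparing an elliptic curve with its Frobenius twist.

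For a morphism $f$ from a smooth complex curve to a Shimura variety of neat level, let $\deg f$ be the degree, on the completed curve, of the log canonical bundle of a toroidal compactification.

\begin{cor}\label{sh}
Let $(\mathbf G,\mathbf X)$ be any Shimura datum and let $\mathrm K=\mathrm K_p\mathrm K^p$ be neat. For each $m$ there is an open normal subgroup $\mathrm K'_p\subset\mathrm K_p$ with the following property. Suppose that $f_1,f_2:U\to\Sh_{\mathrm K}(\mathbf G,\mathbf X)_{\mathbb C}$ pull back $\Sh_{\mathrm K'_p\mathrm K^p}$ to isomorphic torsors on a smooth curve $U$. Then $\deg f_1\equiv\deg f_2\pmod{p^m}$.
\end{cor}

In \S\ref{motivic} we also show that a motivic $\Z_p$-local system on a complex curve which is trivial modulo $p^k$ is trivial, where $k$ depends only on $p$, the rank and the Euler characteristic.

\subsection{Strategy of the proof}

A line bundle with a connection has degree zero. We construct a connection modulo $p^m$ on $\cG(L_1)\otimes\cG(L_2)^{-1}$, which forces the degree to be divisible by $p^m$.

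At each point of the analytic curve, $L_i$ has a Hodge--Tate flag $W_i$ and a nilpotent Higgs field $\theta_i$. The first step is to show that a lift of $W_i$ to $B^+_{\dR}/\Fil^2$ determines a connection on $\cG(L_i)$ at that point. Changing the lift by a tangent vector $v$ changes the connection by a fixed multiple of $\tr(\theta_iv)$. This is the Liouville form on the cotangent bundle of the flag variety.

A congruence between $L_1$ and $L_2$ does not make the flags $W_1$ and $W_2$ close. It does make $\theta_1$ and $\theta_2$ close. We therefore get a point near the Steinberg variety, on whose smooth subvarieties the two Liouville forms agree. This lets us cancel the two ambiguities. The main difficulty is that the relative position of $W_1$ and $W_2$ jumps, and the cancellation has to be uniform across the jumps.

\subsection{Relation to earlier work}

Litt \cite{Li2} proved that a fixed complex curve carries only finitely many $\Q_p$-local systems of geometric origin of a given rank. In \cite{Li1} he proved that such a local system is trivial if it is trivial modulo a power of $p$ which depends on the curve but not on the rank. The content of Theorem \ref{main} is thus its uniformity in the curve.

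Pappas \cite{Pa} attaches a Chern--Simons volume to a $p$-adic local system on a curve. L.~Pan and A.~Petrov have announced formulas relating such classes to Chern classes of Hodge--Tate bundles. Those invariants lie in the Galois cohomology of the field of definition, whereas our estimates are independent of that field.

Several ingredients are borrowed. The use of reduction modulo $p$ to study $p$-power level covers in characteristic zero appears in Farb--Kisin--Wolfson \cite{FKW}. Lemma \ref{sen} is a case of Faltings' theory of small representations \cite{Fa}. For the Kodaira--Spencer map as a Sen operator, see \cite{LZ}, \cite{Pan}, \cite{RC}. The Lagrangian property of the Steinberg variety is classical \cite[\S3.3]{CG}. To our knowledge, Propositions \ref{potential} and \ref{conn} are new.

The result has limits. Outside the case of weights $0,1$ the integer $k$ is not effective, and in that case its value is not optimized. We do not construct new integral models, and we do not address the conjecture of \cite{KPZ} on very good embeddings.

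\subsection{Organization of the paper}

Section \ref{flags} contains the linear algebra of pairs of flags. In \S\ref{periods} we construct the connections and estimate the Higgs fields. Theorem \ref{main} is proved in \S\ref{proof}, and the applications are in \S\ref{apps}.

\medskip
\textbf{Notations:} Let $C$ be the completion of $\bar\Q_p$. Fix a generator $\epsilon$ of $\Z_p(1)$ and a generator $\xi$ of $\ker(A_{\inf}(\cO_C)\to\cO_C)$, and put $\tau=\log[\epsilon]$. The image $\varpi\in C$ of $\tau/\xi$ has $|\varpi|=|p|^{1/(p-1)}$.

A \emph{test field} is a complete algebraically closed extension $F$ of $C$ with a real valuation. We write $\cO$ for its ring of integers, and set $\tO=A_{\inf}(\cO)/\xi^2$ and $\tF=\tO[1/p]$. The sequence
\[
0\to\cO\xrightarrow{\ \xi\ }\tO\to\cO\to0
\]
is exact, and remains exact modulo every power of $p$.

\section{Pairs of flags and their lifts}\label{flags}

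In this section we construct the function which cancels the two Liouville forms. The prime $p$ and the rank $r$ are fixed.

\subsection{Configurations}

\begin{para}
A \emph{thickening} of a local $\Q_p$-algebra $F$ is a $\Q_p$-algebra $\tF$ with an element $\xi$, such that $\tF/\xi=F$ and multiplication by $\xi$ induces an isomorphism $F\simeq\xi\tF$. Test fields carry the thickenings defined above.

Let $\cF$ be the disjoint union of the partial flag schemes of $\Z_p^r$. For a flag $W$, let $\fn(W)$ be the module of endomorphisms which map each step into the preceding one. If $\hW,\hW'\in\cF(\tF)$ both lift $W\in\cF(F)$, we can write $\hW'=(1+\xi v)\hW$ with $v\in\End(F^r)$. For $\theta\in\fn(W)$, set
\[
\langle\theta,\hW'-\hW\rangle=\tr(\theta v).
\]
This is well defined, because $v$ is unique up to endomorphisms preserving $W$. If $F$ is a test field and both lifts lie in $\cF(\tO)$, we can take $v$ integral.
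\end{para}

\begin{para}
A \emph{configuration} over a test field is a tuple $z=(\hW_1,\theta_1,\hW_2,\theta_2)$, where $\hW_i\in\cF(\tO)$ has image $W_i\in\cF(\cO)$, and $\theta_i\in\fn(W_i)\subset\End(\cO^r)$. It has \emph{level} $k$ if $\theta_1\equiv\theta_2\bmod p^k$. It is \emph{exact} if $\theta_1=\theta_2$. The same definitions apply over an affinoid perfectoid space $\Spa(S,S^+)$ over $C$, with $S^+$ in place of $\cO$.
\end{para}

\begin{prop}\label{potential}
For each $m$ there are an integer $k$ and a rule which assigns to every configuration $z$ of level $k$ over a test field $F$ an element $\phi(z)\in F/p^m\cO$, with the following properties.
\begin{enumerate}
\item If $\hW'_i\in\cF(\tO)$ are other lifts of $W_i$, then
\[
\phi(\hW'_1,\theta_1,\hW'_2,\theta_2)=\phi(z)+\langle\theta_1,\hW'_1-\hW_1\rangle-\langle\theta_2,\hW'_2-\hW_2\rangle.
\]
\item The value $\phi(z)$ depends only on $z$ modulo $p^k$. It is invariant under $\GL_r(\Z_p)$ and compatible with isometric $C$-embeddings of test fields. Multiplying both $\theta_i$ by $u\in\cO^\times$ multiplies it by $u$.
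\item If $\theta_1,\theta_2\in\End(\Z_p^r)$, there are lifts $W_i^0\in\cF(\tF)$ of $W_i$ with $\theta_i\in\fn(W_i^0)$ and
\[
\phi(z)=\langle\theta_1,\hW_1-W_1^0\rangle-\langle\theta_2,\hW_2-W_2^0\rangle.
\]
\item Let $z$ be a configuration of level $k$ over $\Spa(S,S^+)$. \'Etale locally on this space, there is an analytic function whose value at every point with values in a test field represents $\phi(z)$.
\end{enumerate}
If we only consider flags $0\subset W_i\subset\cO^r$ with one step, we can take $k=m+2$.
\end{prop}

\subsection{General flags}

\begin{para}
Let $\Sigma$ be the $\Z_p$-scheme of triples $(W_1,W_2,\theta)$ with $\theta\in\fn(W_1)\cap\fn(W_2)$. It carries the one-form $\eta$ whose value on a tangent vector, with components $v_1,v_2$ along the two flags, is $\tr(\theta v_1)-\tr(\theta v_2)$.

If $Y$ is a smooth connected $\Q_p$-variety, the pullback of $\eta$ along any map $Y\to\Sigma$ vanishes. Indeed, $\GL_r$ has finitely many orbits on $\cF\times\cF$, so a dense open subset of $Y$ maps into one orbit. A vector tangent to an orbit can be represented with $v_1=v_2$.

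Now let $F$ be any field over $\Q_p$ with a thickening, let $(W_1,W_2,\theta)\in\Sigma(F)$, and let $\hW_i\in\cF(\tF)$ lift $W_i$. Choose a smooth variety $Y\to\Sigma$ and $y\in Y(F)$ above this point. For example, $Y$ can be the smooth locus of the closure of the point. Lift $y$ to $Y(\tF)$, and let $W_1^0,W_2^0$ be the resulting flags. Set
\begin{equation}\label{phi0}
\phi_0(\hW_1,\hW_2;\theta)=\langle\theta,\hW_1-W_1^0\rangle-\langle\theta,\hW_2-W_2^0\rangle\in F.
\end{equation}
Since $\eta$ vanishes on $Y$, this does not depend on the lift of $y$. It does not depend on $(Y,y)$ either: given a second choice $(Y',y')$, the point $(y,y')$ of $Y\times_\Sigma Y'$ again factors through a smooth variety. It follows that $\phi_0$ is functorial in the thickening and invariant under $\GL_r(\Q_p)$. Using $Y\times\mathbb G_m$, we see that it is homogeneous of degree one in $\theta$.
\end{para}

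\begin{lemma}\label{ultra}
The following hold uniformly over all test fields.
\begin{enumerate}
\item[(a)] Let $Z$ be a closed subscheme of a $\Z_p$-scheme $M$ of finite type. For each $n$ there is $k$ such that a point of $M(\cO)$ which lies in $Z$ modulo $p^k$ is congruent modulo $p^n$ to a point of $Z(\cO)$.
\item[(b)] For each $m$ there is $n$ such that $\phi_0(z)-\phi_0(z')\in p^m\cO$ whenever $z,z'$ are exact configurations which are congruent modulo $p^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
In each case we suppose that there are counterexamples over test fields $F_j$, with $k=j$ in (a) and $n=j$ in (b). Let $\cO^*$ and $\tO^*$ be the ultraproducts of the $\cO_j$ and of the $\tO_j$ for a nonprincipal ultrafilter. Put
\[
R=\cO^*[1/p],\quad\widetilde R=\tO^*[1/p],\quad\fm=\bigcap_ap^a\cO^*,\quad\widetilde\fm=\bigcap_ap^a\tO^*.
\]
Then $R$ is a valuation ring containing $\Q_p$, with maximal ideal $\fm$ and algebraically closed fraction field, and $\widetilde R$ is a thickening of $R$. The ideal $\widetilde\fm$ surjects onto $\fm$ with kernel $\xi\fm$. Hence $\widetilde R/\widetilde\fm$ is a thickening of the field $R/\fm$.

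For (a), we may assume that $M$ is affine. The counterexamples give a point of $M(R)$ whose reduction lies in $Z(R/\fm)$. A maximal subfield of $R$ containing $\Q_p$ maps isomorphically onto $R/\fm$, so this reduction lifts to $Z(R)$. The coordinates of the two $R$-points differ by elements of $\fm$. For almost all $j$ we get a point of $Z(\cO_j)$ congruent to the given one modulo $p^n$, a contradiction.

For (b), the configurations $z_j$ give a point of $\Sigma(R)$ and lifts of its flags to $\widetilde R$. Take a resolution of singularities $Y$ of the closure of the image of $\operatorname{Spec}R$ in $\Sigma_{\Q_p}$. By the valuative criterion, the point lifts to $Y(R)$. By smoothness, it lifts further to $Y(\widetilde R)$. Formula \eqref{phi0} now defines an element $\Phi\in R$. This element is the class of the sequence $(\phi_0(z_j))_j$. Its image in $R/\fm$ is the value of $\phi_0$ on the reduction of $(z_j)$ modulo $\widetilde\fm$.

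The sequences $(z_j)$ and $(z'_j)$ have the same reduction. So $\Phi-\Phi'\in\fm$, and $\phi_0(z_j)-\phi_0(z'_j)\in p^m\cO_j$ for almost all $j$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{potential}, except for its last sentence]
Choose $n\geq m$ as in Lemma \ref{ultra}(b). By part (a) and the smoothness of $\cF$, if $k>n$ is large then every configuration $z$ of level $k$ is congruent modulo $p^{n+1}$ to an exact one. Define $\phi(z)=\phi_0(z')\bmod p^m$, where $z'$ is any exact configuration congruent to $z$ modulo $p^n$. This is well defined by the choice of $n$.

Property (2) follows from the corresponding properties of $\phi_0$. For (1), write $\hW'_i=(1+\xi v_i)\hW_i$ with $v_i$ integral, and apply the same matrices to the flags of $z'$.

We next prove that (3) holds for large $k$. Choose $Q_i\in\cF(\Z_p)$ with $\theta_i\in\fn(Q_i)$. Obtain $W_i^0$ by lifting $W_i$ through a smooth variety which maps to the $\Q_p$-scheme $\{W:\theta_i\in\fn(W)\}$. Then $\langle\theta_i,\hW_i-W_i^0\rangle=\phi_0(\hW_i,Q_i;\theta_i)$, so we must show that
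\begin{equation}\label{three}
\phi(z)\equiv\phi_0(\hW_1,Q_1;\theta_1)-\phi_0(\hW_2,Q_2;\theta_2)\pmod{p^m}.
\end{equation}
If $\theta_1=\theta_2$, this follows by using the product of the two smooth varieties in \eqref{phi0}. Suppose that \eqref{three} fails for a sequence of configurations with $k\to\infty$. By compactness, we may assume that $\theta_1$ and $\theta_2$ converge to some $N\in\End(\Z_p^r)$, and that $Q_i$ converges to $Q'_i$. Apply Lemma \ref{ultra}(a) to $\{W:N\in\fn(W)\}$. Far out in the sequence, $\hW_i$ is congruent modulo $p^n$ to a flag $\hW'_i$ with $N\in\fn(W'_i)$. Replacing $(\hW_i,Q_i,\theta_i)$ by $(\hW'_i,Q'_i,N)$ changes no term of \eqref{three} modulo $p^m$. This returns us to the case $\theta_1=\theta_2$, a contradiction.

For (4), let $x\in\Spa(S,S^+)$. At $x$, the configuration $z$ is congruent modulo $p^{n+1}$ to an exact one, whose underlying point comes from a smooth variety $Y\to\Sigma$. After moving this point slightly on $Y$, we may assume that it is defined over a finite extension of the residue field of $x$. It then extends to a $Y$-valued point of an affinoid \'etale neighborhood of $x$. After shrinking the neighborhood, this point is congruent to $(W_1,\theta_1,W_2,\theta_2)$ modulo $p^n$ throughout. Lift its flags to flags congruent to the $\hW_i$ modulo $p^n$, and lift the $Y$-valued point to $B^+_{\dR}/\xi^2$. Formula \eqref{phi0} gives the required function.
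\end{proof}

\subsection{Flags with one step}

We now give a direct construction which proves the last sentence of Proposition \ref{potential}. Here $\theta\in\fn(W)$ means that $\operatorname{im}\theta\subset W\subset\ker\theta$.

\begin{para}\label{tame}
Let $\hat\theta\in\End(\tO^r/p^k)$ lift $\theta\in\End(\cO^r/p^k)$. Call $\hat\theta$ \emph{tame} if, for $1\leq a\leq k$, every vector $e$ with $\theta e\equiv0\bmod p^a$ has a lift $\hat e$ with $\hat\theta\hat e\equiv0\bmod p^{a-1}$.

Suppose that $\theta$ is diagonal, with entries $d_j$, for suitable bases of the source and the target. If $d_j=0$, lift it to $0$. Otherwise choose $a_j\geq0$ with $|p^{a_j+1}|\leq|d_j|\leq|p^{a_j}|$, and lift $d_j$ to an element of $p^{a_j}\tO$. For any lifts of the bases, the resulting matrix is tame. In particular, a matrix over $\Z_p$ is a tame lift of itself. Applying the construction to $\theta:\cO^r/W\to W$, we see that every $\theta\in\fn(W)$ has a tame lift in $\fn(\hW)$.
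\end{para}

\begin{lemma}\label{tr}
Let $\hat\theta$ and $\hat\theta+\xi\delta$ be tame lifts of $\theta$. Let $Z$ be an integral matrix with $Z\theta\equiv\theta Z\equiv0\bmod p^k$. Then $\tr(\delta Z)\equiv0\bmod p^{k-2}$.
\end{lemma}

\begin{proof}
We may take $\theta=\operatorname{diag}(d_j)$. Let $a_j\leq k$ be maximal with $p^{a_j}\mid d_j$. Apply the tameness of both lifts to the $j$-th basis vector and subtract. This gives $\delta_{ij}\in d_i\cO+p^{a_j-1}\cO$. On the other hand, $Z_{ji}d_i$ and $d_jZ_{ji}$ lie in $p^k\cO$, and so does $p^{a_j+1}Z_{ji}$. Hence $\delta_{ij}Z_{ji}\in p^{k-2}\cO$ for all $i,j$.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{potential}]
Let $z$ have level $k$, and write $\theta$ for $\theta_1\equiv\theta_2\bmod p^k$. Choose tame lifts $\hat\theta_i\in\fn(\hW_i)$ and write $\hat\theta_1-\hat\theta_2\equiv\xi\delta\bmod p^k$. Choose an integral matrix $P$ with $P\theta\equiv\theta$ and $\theta P\equiv0$. Any projector $P_i$ onto $W_i$ will do. Define
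\[
\phi(z)=-\tr(\delta P)\bmod p^{k-2}.
\]
By Lemma \ref{tr}, this does not depend on $P$. Changing $\hat\theta_i$ changes $\delta$ by an element of $\fn(W_i)$, whose product with $P_i$ has trace zero. So $\phi$ is well defined, and (2) is clear.

If $\hW_1$ is replaced by $(1+\xi v)\hW_1$, we may replace $\hat\theta_1$ by its conjugate $\hat\theta_1+\xi[v,\theta]$. Since $-\tr([v,\theta]P)\equiv\tr(\theta v)$, this gives (1) for the first flag. The second is symmetric.

For (3), take any lifts $W_i^0$ with $\theta_i\in\fn(W_i^0)$; we saw above that they exist. Write $\hW_i=(1+\xi v_i)W_i^0$. Choose $\hat\theta_i\in\fn(\hW_i)$ to lift $\theta_i$ exactly, and write $\hat\theta_i=\theta_i+\xi\delta_i$. Then $\delta_i-[v_i,\theta_i]\in\fn(W_i)[1/p]$, so $-\tr(\delta_iP_i)=\tr(\theta_iv_i)$. Since $\theta_i$ is itself a tame lift, Lemma \ref{tr} gives $\tr(\delta_iP)\equiv\tr(\delta_iP_i)$. As $\delta\equiv\delta_1-\delta_2$, this proves (3).

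For (4), put $\theta_i:\cO^r/W_i\to W_i$ in diagonal form over the valuation ring of a point $x\in\Spa(S,S^+)$. Modulo $p^k$, the bases and the inequalities of \ref{tame} extend to a rational neighborhood of $x$. Thus $\hat\theta_i$, $\delta$ and $P$ can be chosen over this neighborhood.
\end{proof}

\section{Connections on the Griffiths bundle}\label{periods}

In this section $L$ is an admissible local system as in \ref{setup}. We enlarge $K$ whenever convenient.

\subsection{Charts and periods}

\begin{para}\label{charts}
Choose a strictly semistable model $\fX$ of $X$ in which $D$ extends to disjoint sections of the smooth locus. Cover its formal completion by affine opens, each with a function $t$, of one of three kinds:
\begin{enumerate}
\item $t$ is an invertible \'etale coordinate, and the open set misses $D$;
\item $t$ is an \'etale coordinate which cuts out $D$;
\item the open set misses $D$ and is \'etale over $tu=\pi$, for a nonzero $\pi\in\cO_K$.
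\end{enumerate}
We call the generic fiber $V$ of such an open set, together with $t$, a \emph{chart}. In every case $\dlog t$ generates $\omega_\fX(D)$. We give $\Omega^1(\log D)$ the resulting metric, so that $|\dlog t|=1$. Put $\partial=t\,d/dt$.
\end{para}

\begin{para}
Let $\widetilde V\to V_C$ be the pro-Kummer \'etale cover obtained by adjoining all roots of $t$ and trivializing $L$. It is affinoid perfectoid, with rings $(S,S^+)$. Put $T=L(\widetilde V)$ and $B=\mathbb B^+_{\dR}(\widetilde V)$.

We use the following facts from \cite[\S\S2.3, 3.2--3.4]{DLLZ}; away from $D$ they are in \cite[\S\S6--7]{Sch}. There is an isomorphism
\[
L\otimes\cO\mathbb B_{\dR,\log}\simeq H\otimes\cO\mathbb B_{\dR,\log}
\]
of filtered modules with connection. Over $\widetilde V$, the ring $\cO\mathbb B^+_{\dR,\log}$ is $B[[y]]$, where $y=\log(t/[t^\flat])$ lies in $\Fil^1$ and $\partial y=1$. Setting $y=0$ gives a map $\cO(V)\to B$ and an identification
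\begin{equation}\label{rees}
T\otimes B=\sum_i\tau^{-i}\Fil^iH\otimes_{\cO(V)}B.
\end{equation}
Another choice of $t$ or of $t^\flat$ amounts to setting $y=\tau b$ for some $b\in B$. By Taylor's formula, this changes \eqref{rees} by
\begin{equation}\label{taylor}
\sum_{j\geq0}\frac{b^j}{j!}\,(\tau\nabla_\partial)^j.
\end{equation}
In particular, a deck transformation which multiplies $t^\flat$ by $\epsilon^c$ acts on sections of $H$, viewed in $T\otimes B[1/\tau]$, by \eqref{taylor} with $b=c$.
\end{para}

\begin{para}\label{split}
Choose a splitting $H=\bigoplus H^i$ of the filtration on $V$. Let $\Theta$ act by $i$ on $H^i$. Decompose $\nabla_\partial$ according to degree:
\[
\nabla_\partial=\theta+\nabla_0+\nabla_1+\cdots.
\]
The component $\theta$ has degree $-1$ and is the Kodaira--Spencer map. The component $\nabla_0$ defines a logarithmic connection on each $\gr^iH$, and hence a logarithmic connection $\nabla^{\mathrm{spl}}$ on $\cG(L)$.

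By \eqref{rees} we have $T\otimes B=\bigoplus\tau^{-i}H^i\otimes B$. In terms of these summands,
\begin{equation}\label{tauconn}
\tau\nabla_\partial=\theta+\tau\nabla_0+\tau^2\nabla_1+\cdots.
\end{equation}
Let $\tW$ be the flag in $T\otimes B/\tau^2$ with steps $\bigoplus_{j\leq i}\tau^{-j}H^j\otimes B/\tau^2$, and let $W$ be its reduction modulo $\tau$. We regard $\theta$ as an element of $\fn(W)\subset\End(T\otimes S)$.

By \eqref{tauconn}, the operator \eqref{taylor} preserves $\tW$. Modulo $\tau$ it equals $\exp(b\theta)$, which commutes with $\theta$. Therefore, for a given splitting, $\tW$ and $\theta\dlog t$ do not depend on $t$ or $t^\flat$, and are invariant under deck transformations.
\end{para}

\subsection{The connection attached to a lift}

\begin{para}
Logarithmic connections on a line bundle form a torsor under $\Omega^1(\log D)$. Let $x$ be a point of $\widetilde V$ with values in a test field $F$. A \emph{connection at $x$} is a point of the fiber of this torsor at $x$. If $x$ lies over $D$, it has a residue in $F$.

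Let $\hW$ be any lift of $W(x)$ to a flag in $T\otimes\tF$. Define a connection on $\cG(L)$ at $x$ by
\begin{equation}\label{defconn}
\nabla_{\hW}=\nabla^{\mathrm{spl}}-\varpi^{-1}\langle\theta,\hW-\tW\rangle\dlog t.
\end{equation}
\end{para}

\begin{prop}\label{conn}
\begin{enumerate}
\item The flag $W$, the Higgs field $\theta\dlog t$ and the connection $\nabla_{\hW}$ do not depend on the chart, on $t^\flat$ or on the splitting.
\item Suppose that $x$ lies over $D$. Then $\theta(x)$ is the logarithm $N\in\End(T)[1/p]$ of the local monodromy. If $W^0$ is a lift of $W(x)$ with $N\in\fn(W^0)$, then $\nabla_{W^0}$ has residue zero.
\end{enumerate}
\end{prop}

\begin{proof}
Since $[\Theta,\theta]=-\theta$, every endomorphism $v$ satisfies
\begin{equation}\label{theta}
\tr(\Theta[\theta,v])=-\tr(\theta v).
\end{equation}

For (1), by \ref{split} it remains to change the splitting. A second splitting has summands $(1+v_1+v_2+\cdots)H^i$, where $v_j$ has degree $j$. The new summands of $T\otimes B$ are obtained from the old ones by applying $1+\tau v_1+\tau^2v_2+\cdots$. So $W$ and $\theta$ are unchanged, and $\tW$ is replaced by $(1+\tau v_1)\tW$. The second term of \eqref{defconn} therefore increases by $\tr(\theta v_1)\dlog t$.

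The operator $\nabla_0$ is replaced by $\nabla_0+[\theta,v_1]$. By \eqref{theta}, the connection $\nabla^{\mathrm{spl}}$ decreases by $\tr(\theta v_1)\dlog t$. The two changes cancel.

For (2), the inertia group fixes $x$ and acts trivially on $B^+_{\dR}(F)$. Formula \eqref{taylor} shows that $N$ corresponds to $\tau\operatorname{Res}\nabla$. By \eqref{tauconn}, we get $N\equiv\theta+\tau A\bmod\tau^2$, where $A$ is the residue of $\nabla_0$. In particular $\theta(x)=N$.

Write $W^0=(1+\tau v)\tW$. The hypothesis says that $\theta+\tau(A+[\theta,v])$ lies in $\fn(\tW)$. Hence $\tr(\Theta(A+[\theta,v]))=0$. By \eqref{theta}, this trace is $\tr(\Theta A)-\tr(\theta v)$, which is the residue of $\nabla_{W^0}$.
\end{proof}

\subsection{An estimate for the Higgs field}

\begin{lemma}\label{sen}
Let $T'\subset T[1/p]$ be a lattice which is stable under $\Gal(\widetilde V/V_C)$, and suppose that this group acts trivially on $T'/p^2$. Then $\theta\in p\End(T'\otimes S^+)$.
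\end{lemma}

\begin{proof}
By the maximum principle, it suffices to prove $|\theta|\leq|p|^{3/2}$ at the points of $\widetilde V$ above the Shilov boundary of $V_C$. Let $E$ be the completed residue field of a Shilov point, and let $F$ be its completed algebraic closure. Give $T'\otimes F$ the norm defined by $T'$.

A constant multiple of $t^{\pm1}$ is a unit of $\cO_E$ whose residue is a separating transcendence basis. So the completion $E_\infty$ of $E(t^{1/p^\infty})$ is perfectoid, and is the completed orthogonal sum of the lines $Et^a$, for $a\in\Z[1/p]/\Z$. Let $\gamma$ be the automorphism which multiplies $t^\flat$ by $\epsilon$, and put
\[
M=(T'\otimes F)^{\Gal(F/E_\infty)}.
\]
Over a perfectoid field, a cocycle congruent to $1$ modulo $p^2$ is the coboundary of a matrix congruent to $1$ modulo $p^{3/2}$. This is Tate--Sen descent \cite[\S3.2]{BC}, in which the constant $c_1$ may here be taken arbitrarily small. Hence $M$ has an $E_\infty$-basis $(b_j)$ which is orthonormal in $T'\otimes F$ and satisfies $|\gamma b_j-b_j|\leq|p|^{3/2}$.

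Write $M=M_0\oplus M_1$, where $M_0=\bigoplus Eb_j$ and $M_1$ is the closed span of the $Et^ab_j$ with $a\neq0$. Let $\gamma_0$ act on $M$ by $\gamma$ on the coefficients only. For $e=e_0+e_1$ we have
\[
|(\gamma-\gamma_0)e|\leq|p|^{3/2}|e|,\qquad\gamma_0e_0=e_0,\qquad|(\gamma_0-1)e_1|\geq|p|\,|e_1|.
\]
It follows that $\gamma-1$ preserves the set of nonzero vectors with $|e_1|\geq|e_0|$.

The subspace $M'=\bigoplus\tau^{-i}H^i\otimes E$ of $M$ has dimension $r$ over $E$. On it, $\gamma$ acts by the unipotent operator $\exp\theta$. So every nonzero $e\in M'$ satisfies $|e_1|<|e_0|$. The projection $M'\to M_0$ is therefore an isometric isomorphism, and the preimages of the $b_j$ form an orthonormal basis of $T'\otimes F$. For $e\in M'$ we obtain
\[
|(\gamma-1)e|=|((\gamma-1)e)_0|\leq|p|^{3/2}|e|.
\]
Taking the logarithm of $\gamma|_{M'}$ gives $|\theta|\leq|p|^{3/2}$.
\end{proof}

\begin{cor}\label{close}
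Let $L_1,L_2$ be admissible and geometrically trivial modulo $p^2$. Suppose given a geometric isomorphism $L_1/p^k\simeq L_2/p^k$ with $k\geq2$, and choose bases of $T_1,T_2$ compatible with it. Then $\theta_1,\theta_2$ are integral, and $\theta_1\equiv\theta_2\bmod p^{k-1}$.
\end{cor}

\begin{proof}
Integrality follows from Lemma \ref{sen}. Now put
\[
T'=\{(e,e')\in T_1\oplus T_2:e\equiv e'\bmod p^{k-2}\}.
\]
A deck transformation acts by matrices $g_1\equiv g_2\bmod p^k$, both congruent to $1$ modulo $p^2$. For $(e,e')\in T'$, we have
\[
(g_1-1)e-(g_2-1)e'=(g_1-g_2)e+(g_2-1)(e-e')\equiv0\pmod{p^k}.
\]
So the action on $T'/p^2$ is trivial. Apply Lemma \ref{sen} to $L_1\oplus L_2$ and this lattice, and evaluate $\theta_1\oplus\theta_2$ on the vectors $(e,e)$.
\end{proof}

\section{Proof of the main theorem}\label{proof}

We first show that approximate connections give divisibility of degrees. We then construct such connections from the results of \S\S\ref{flags}--\ref{periods}.

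\subsection{Approximate connections}

\begin{lemma}\label{degree}
Let $\cG$ be a line bundle on $X_C$. Suppose that the adic space $X_C$ has a finite affinoid cover $(V_a)$, with logarithmic connections $\nabla_a$ on $\cG|_{V_a}$. Assume that $|\nabla_a-\nabla_b|\leq|p|^m$ at all rank one points of $V_a\cap V_b$, and that all residues of the $\nabla_a$ lie in $p^m\cO_C$. Then $p^m$ divides $\deg\cG$.
\end{lemma}

\begin{proof}
We may assume that each $V_a$ lies in a chart. By semistable reduction \cite{BL}, there is a semistable model $\fX'$ over $\cO_C$, dominating $\fX$, such that the $V_a$ are generic fibers of formal open subsets. We can arrange that $D$ extends to disjoint sections of the smooth locus. After refining the cover, these open subsets are affine, and each section of $D$ meets only one of them.

The form $\dlog t$ is a section of $\omega_{\fX'}(D)$ over the preimage of its chart. Indeed, this holds on the generic fiber. It also holds at each generic point of the special fiber, where $t$ is a constant times a unit. Hence $\nabla_a-\nabla_b$ is a section of $p^m\omega_{\fX'}(D)$.

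Subtract from each $\nabla_a$ a section of $p^m\omega_{\fX'}(D)$ with the same residues. We obtain connections without poles, whose differences form a cocycle with values in $p^m\omega_{\fX'}$. This cocycle represents the Atiyah class of $\cG$, so its trace is $\pm\deg\cG$. The trace map on $H^1(\fX',\omega_{\fX'})$ takes values in $\cO_C$, and the lemma follows.
\end{proof}

\subsection{Construction of the connection}

\begin{prop}\label{small}
Let $k_0$ be the integer which Proposition \ref{potential} attaches to $m+4$. Let $L_1,L_2$ be admissible of rank $r$, geometrically trivial modulo $p^2$, and geometrically isomorphic modulo $p^{k_0+1}$. Then $h(L_1)\equiv h(L_2)\pmod{p^m}$.
\end{prop}

\begin{proof}
Put $\cG=\cG(L_1)\otimes\cG(L_2)^{-1}$. Let $x$ be a point of $X_C$ with values in a test field. Choose a chart containing $x$, a lift of $x$ to $\widetilde V$, and bases of $T_1,T_2$ compatible with the given isomorphism. Since $\cF$ is smooth and proper, the flags $W_i(x)$ have lifts $\hW_i\in\cF(\tO)$. By Corollary \ref{close}, the tuple $z=(\hW_1,\theta_1,\hW_2,\theta_2)$ is a configuration of level $k_0$. Define a connection on $\cG$ at $x$ by
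\[
\Psi(x)=\nabla_{\hW_1}-\nabla_{\hW_2}+\varpi^{-1}\phi(z)\dlog t.
\]
As $|\varpi|\geq|p|$, this is defined modulo $p^{m+3}\cO\dlog t$.

By Proposition \ref{potential}(1) and \eqref{defconn}, the class $\Psi(x)$ does not depend on the lifts $\hW_i$. By Propositions \ref{potential}(2) and \ref{conn}(1), it does not depend on the bases, the lift of $x$ or the chart. Here we use that a change of chart multiplies both $\theta_i$ by the same unit. In particular, $\Psi(x)$ is invariant under isometric automorphisms of the test field over the residue field of $x$.

Suppose that $x\in D$. By Proposition \ref{conn}(2), the integral matrices $\theta_i$ have entries in $\Z_p$. For the lifts $W_i^0$ of Proposition \ref{potential}(3), we have $\Psi(x)=\nabla_{W_1^0}-\nabla_{W_2^0}$. By Proposition \ref{conn}(2), the residue of $\Psi(x)$ is zero modulo $p^{m+3}$.

It remains to approximate $\Psi$ by analytic connections. Let $x$ be any point of the adic space $X_C$. Trivialize $\cG$ near $x$ and divide by $\dlog t$, so that connections become functions. Near a point of $\widetilde V$ above $x$, the flags $W_i$ are defined over the ring of integral functions and lift to $A_{\inf}/\xi^2$. By Proposition \ref{potential}(4), there is an \'etale neighborhood $V'$ of this point on which $\Psi$ is represented by an analytic function $\psi$.

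Let $E$ be the completed residue field of $x$, with its rank one valuation. The value $\psi(x)$ lies in the completed algebraic closure of $E$, and differs from each of its conjugates by at most $|p|^{m+3}$. Ax's theorem \cite{Ax} says that its distance from $E$ is at most this bound times $|p|^{-p/(p-1)^2}$. Since $p/(p-1)^2\leq2$, there is an analytic function $f$ near $x$ with
\[
|\psi(x)-f(x)|<|p|^m.
\]
The inequality $|\psi-f|\leq|p|^m$ then holds on a neighborhood in $V'$. The image of this neighborhood in $X_C$ is open and contains $x$.

Thus every point has an affinoid neighborhood carrying an analytic logarithmic connection within $|p|^m$ of $\Psi$ at all rank one points. Finitely many of these cover $X_C$, and Lemma \ref{degree} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $k\geq2$, and let $U'\to U_{\bar K}$ be the connected Galois cover which trivializes $L_1/p^2$. It also trivializes $L_2/p^2$. Its degree $d$ divides $|\GL_r(\Z/p^2)|$, so $v_p(d)\leq2r^2$. Since the residues are nilpotent, the filtered bundles $H$ commute with pullback to the completed curve. Pullback therefore multiplies each $h(L_i)$ by $d$.

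Now apply Proposition \ref{small} on $U'$, with $m+2r^2$ in place of $m$. If the filtrations only jump in degrees $0$ and $1$, the flags have one step. We can then take $k_0=m+2r^2+6$, and so $k=m+2r^2+7$.
\end{proof}

\section{Shimura varieties and motivic local systems}\label{apps}

In this section we deduce the results over the complex numbers. Choose an isomorphism of fields $\iota:\bar\Q_p\simeq\mathbb C$. Via $\iota$, any finite collection of complex varieties and morphisms descends to a finite extension of $\Q_p$.

\subsection{Abelian varieties and Shimura varieties}

\begin{proof}[Proof of Corollary \ref{ab}]
Extend the $A_i$ to abelian schemes $f_i$ over a common open curve, and put $L_i=R^1f_{i*}\Z_p$. These local systems are de Rham, with associated bundle the relative de Rham cohomology \cite[Thm.~8.8]{Sch}. They are admissible by semistability. The subbundle $\Fil^1$ of the canonical extension is $\omega_{A_i}$, so $h(L_i)=\deg\omega_{A_i}$. Apply Theorem \ref{main} with $r=2g$.
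\end{proof}

\begin{proof}[Proof of Corollary \ref{sh}]
Choose a $\mathrm K_p$-stable lattice $\Lambda$ in $\operatorname{Lie}\mathbf G^{\mathrm{ad}}_{\Q_p}$, and let $L$ be the associated local system on the Shimura variety. It is de Rham by \cite[Thm.~1.2]{LZ}. By \cite[Thm.~1.2]{DLLZ}, its filtered connection is the automorphic one. The only graded pieces in nonzero degree are $\gr^1=\Omega^1$ and its dual $\gr^{-1}$.

The local monodromy of $f_i^*L$ is quasi-unipotent, hence unipotent because the level is neat. So $f_i^*L$ is admissible, and $h(f_i^*L)=2\deg f_i$. Take for $\mathrm K'_p$ the kernel of the action on $\Lambda/p^k$, where $k=k(p,\dim\mathbf G^{\mathrm{ad}},m+1)$.
\end{proof}

\subsection{Motivic local systems}\label{motivic}

\begin{para}
Let $U$ be a smooth connected complex curve. Call a $\Z_p$-local system $L$ on $U$ \emph{motivic} if $L\otimes\Q_p$ is the image of an idempotent on $R^wf_*\Q_p$, where $f$ is smooth and projective and the idempotent is a $\Q_p$-linear combination of relative algebraic correspondences. We place no bound on the degree of the field of traces of $L$.

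For each $\iota$, the local system $L\otimes_\iota\mathbb C$ underlies a polarizable complex variation of Hodge structure. If the local monodromy is unipotent, let $h_\iota(L)$ be the degree of its Griffiths bundle.
\end{para}

\begin{cor}
Given $p$, $r$ and $e\geq0$, there is an integer $k$ such that the following hold on every smooth connected complex curve $U$ with $\chi(U)\geq-e$.
\begin{enumerate}
\item Two motivic local systems of rank $r$ with unipotent local monodromy which are isomorphic modulo $p^k$ have the same degree $h_\iota$, for every $\iota$.
\item A motivic local system of rank $r$ which is trivial modulo $p^k$ is trivial.
\end{enumerate}
\end{cor}

\begin{proof}
Griffiths positivity and the Arakelov inequality \cite{Pe}, \cite{JZ} give $0\leq h_\iota(L)\leq c(r)e$, with $h_\iota(L)=0$ only if $L\otimes_\iota\mathbb C$ is unitary. The constant depends only on $r$, because the Hodge filtration of an irreducible variation has no gaps.

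Via $\iota$, a motivic local system with unipotent local monodromy descends to an admissible one over some finite extension of $\Q_p$, and $h(L)=h_\iota(L)$. Part (1) follows from Theorem \ref{main}, with $m$ chosen so that $p^m>c(r)e$.

For (2), take $k\geq2$. The local monodromy is quasi-unipotent and congruent to $1$ modulo $p^2$, so it is unipotent. Comparing $L$ with the constant local system, we find that $L\otimes_\iota\mathbb C$ is unitary for every $\iota$. The monodromy representation is a summand of an integral one, so it is defined over the ring of integers of a number field. All its Galois conjugates are unitary, and its image is therefore finite. A finite subgroup of $1+p^2\End(\Z_p^r)$ is trivial.
\end{proof}

\end{document}
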